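\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\rb}{\overline\rho}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[An unconditional integral representation for $GSp(4)\times GL(2)$]{An unconditional integral representation for $GSp(4)\times GL(2)$ and the non-vanishing of fundamental Fourier coefficients}
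\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Saha's explicit integral representation of the degree eight $L$-function of a Siegel newform $F$ and an elliptic newform of squarefree levels needs an imaginary quadratic field, inert at the levels, at whose discriminant $F$ has a non-zero Fourier coefficient. We prove that such fields exist in every even weight $k\ge4$. If $F$ is not a Saito--Kurokawa lift, we prove that the requirement is met by $100\%$ of the admissible fields of prime discriminant, and by $100\%$ of those with any fixed number of odd ramified primes. This comes from a density one theorem for Fourier coefficients in arbitrary level, which we obtain from the mod $2$ Galois representations attached to Fourier--Jacobi coefficients. We deduce a non-vanishing theorem for central values.
\end{abstract}
\maketitle

\section*{Introduction}
An integral representation says something about an $L$-function only when the constant in front of the Euler product is non-zero. For generic representations this constant is a Whittaker coefficient and causes no trouble. For holomorphic Siegel modular forms it is built from Fourier coefficients of fundamental discriminant, whose non-vanishing is a question about central $L$-values. This paper deals with that question for Furusawa's integral~\cite{Fu} on $GSp(4)\times GL(2)$.

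We recall the setting of Saha~\cite{Sa1}. Let $M,N$ be odd and squarefree. Let
$$F(Z)=\sum_{T>0}a(T)e(\tr(TZ))$$
be a Siegel newform of genus $2$ for the Borel congruence subgroup $B(M)$, and let $g$ be a newform for $\Gamma_0(N)$, both of the same even weight $k\ge4$. Write $\Phi,\Psi$ for their adelizations and $\pi,\sigma$ for the associated representations. Call $d>0$ \emph{admissible} if $-d$ is the discriminant of $L=\Q(\sqrt{-d})$ and every prime dividing $MN$ is inert in $L$. Say that an integer $D$ \emph{occurs in $F$} if $a(T)\neq0$ for some $T$ with $4\det T=D$. The global theorems of~\cite{Sa1} are proved under the hypothesis
\begin{equation}\label{hyp}\tag{H}
\text{some admissible $d$ occurs in $F$.}
\end{equation}
Each such $d$ gives an integral representation, by means of an Eisenstein series on $GU(2,2;L)$. We prove (H), and show that exceptions are rare.

The underlying result has no restriction on the level. Let $S$ be a finite set of primes containing $2$. A non-zero Siegel cusp form of genus $2$ and weight $k\ge2$ will be called \emph{tempered outside $S$} if it is attached to an automorphic form $\Phi$ on $GSp_4(\A)$ such that:
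\begin{enumerate}
\item $\Phi$ generates a multiple of an irreducible representation $\pi$ with trivial central character;
\item $\Phi$ is fixed by the diagonal matrices of $GSp_4(\widehat\Z)$ and by $U(\widehat\Z)$, where $U$ is the unipotent radical of the Siegel parabolic;
\item for $q\notin S$, the group $GSp_4(\Z_q)$ fixes $\Phi$, and $\pi_q$ is tempered.
\end{enumerate}

\medskip\noindent
\textbf{Theorem A.} \emph{Let $F$ be tempered outside $S$, let $D_0$ occur in $F$, and fix $\kappa\ge1$. Consider the positive integers $D\le X$ such that $D/D_0\in(\Z_q^\times)^2$ for all $q\in S$, and whose prime-to-$S$ part is a product of $\kappa$ distinct primes. The proportion of these that occur in $F$ tends to $1$ as $X\to\infty$.}
\medskip

Now return to the pair $(F,g)$. For $d$ admissible and $\Lambda$ a ring class character of $L$ of conductor $M$, let $a(\Lambda)$ be the $\Lambda$-weighted sum of the Fourier coefficients of discriminant $-d$, and $E_{\Psi,\Lambda}$ the Eisenstein series, defined in~\cite[\S\S8.3--8.4]{Sa1}. Let $\rho(\Lambda)$ be the automorphic induction of $\Lambda$.

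\medskip\noindent
\textbf{Theorem B.} \emph{Hypothesis \textup{(H)} always holds. Suppose moreover that $F$ is not a Saito--Kurokawa lift, which is automatic if $M>1$, and fix $\kappa\ge1$. Then, for a subset of relative natural density one of the admissible $d$ with exactly $\kappa$ odd prime factors, there is a $\Lambda$ with $a(\Lambda)\neq0$ and
$$\int_{Z(\A)GSp_4(\Q)\bs GSp_4(\A)}E_{\Psi,\Lambda}(h,s)\overline\Phi(h)\,dh=C(s)\,L(3s+\tfrac12,\pi\times\sigma),$$
where $C(s)$ is the non-zero function}
\begin{multline*}
\frac{\pi\,\overline{a(\Lambda)}\,(4\pi)^{-3s-\frac{3k}2+\frac32}\,d^{-3s-\frac k2}\,\Gamma(3s+\frac{3k}2-\frac32)}{(6s+k-1)\,\zeta_{MN}(6s+1)\,L_M(3s+1,\sigma\times\rho(\Lambda))}\\
\times\prod_{p\mid MN}\frac1{p^2+1}\prod_{p\mid M,\ p\nmid N}\frac1{p+1}\prod_{p\mid(M,N)}\frac{(1-p)p^{-6s-3}}{1-a_pw_pp^{-3s-3/2}}.
\end{multline*}

Here a subscript on $\zeta$ or $L$ removes the Euler factors at its prime divisors, and $a_p,w_p$ are the signs attached to $\sigma_p,\pi_p$ in~\cite{Sa1}. The evaluation of the integral is Saha's; our contribution is the existence and abundance of pairs $(d,\Lambda)$ for which it is non-zero. Together with the work of Furusawa and Morimoto~\cite{FM}, this has a consequence for central values.

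\medskip\noindent
\textbf{Theorem C.} \emph{Suppose $F$ is not a Saito--Kurokawa lift. For each pair $(d,\Lambda)$ of Theorem B and every sufficiently large finite set of places $\Sigma$, we have $L^\Sigma(\frac12,\pi\times\rho(\Lambda))\ne0$. In particular, if $M=1$, then for $100\%$ of the primes $p\equiv3\pmod4$ this holds for some ideal class character of $\Q(\sqrt{-p})$.}
\medskip

The existence of non-zero fundamental coefficients was proved by Saha~\cite{Sa2} in level one and by Saha and Schmidt~\cite{SaS} for Siegel congruence subgroups of squarefree level. J\"a\"asaari, Lester and Saha~\cite{JLS} obtained $X^{1-\epsilon}$ such discriminants up to $X$. For other genera and levels, and further quantitative results, see B\"ocherer--Das~\cite{BD}, Anamby--Das~\cite{AD} and Das--Sarkar~\cite{DS}; prime discriminants are treated in~\cite{BD} when the genus is odd. To our knowledge, (H) was open for $M>1$, and no density one statement was known even for $M=1$.

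The algebraicity theorem of~\cite{Sa1} has already been freed from (H) by Morimoto~\cite{Mo}; see also Liu~\cite{Li} and Loeffler--Rivero~\cite{LR}. These papers avoid the hypothesis by using other test vectors or another integral. They do not decide whether the integral of the newform itself vanishes.

Let us describe the proof. As in~\cite{Sa2}, we pass from $F$ to forms of half-integral weight through its Fourier--Jacobi coefficients. Following Ono and Skinner~\cite{OS}, we regard these modulo $2$ as forms of integral weight, so that their coefficients are governed by Galois representations. One form can only give a positive proportion in this way. To reach density one we show that every Chebotarev class is cut further by a new representation, made irreducible by a supercuspidal type at an auxiliary prime $\ell$. The choice of $\ell$ is modelled on the good dihedral primes of Khare and Wintenberger~\cite{KW}.

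There are two difficulties. The new representation has to survive reduction modulo $2$ in a combination of \emph{fundamental} coefficients; Sections~\ref{s:local} and~\ref{s:construct} arrange this by comparing the spherical vector with a Howe vector. Also, the proportion gained must not decay too quickly. When the image is non-solvable, Section~\ref{s:groups} gives a bound independent of the level. When it is dihedral we gain only $c/p$ from the index prime $p$, but these gains accumulate and $\sum1/p$ diverges.

\subsection*{Notation}
\begin{itemize}
\item $G=GSp(4)$ is defined by the matrix $\left(\begin{smallmatrix}0&1_2\\-1_2&0\end{smallmatrix}\right)$, and $e(x)=e^{2\pi ix}$.
\item We write $Z=\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)$ and $[n,r,m]=\left(\begin{smallmatrix}n&r/2\\r/2&m\end{smallmatrix}\right)$. The Fourier coefficients of a form $F'$ are $a(T;F')$.
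\item $SL_2$ is embedded in $Sp_4$ through the first and third coordinates. The elements $x_0(b),x_2(b),x_3(b)$ of $U$ add $b$ to $\tau,z,\tau'$ respectively, and $x_-(b)$ is the transpose of $x_0(b)$. We put $x_1(b)=\diag(A,(A^T)^{-1})$ with $A=\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$.
\item $H$ is the Heisenberg group generated by $x_1,x_2,x_3$. The Jacobi group $G^J=SL_2\ltimes H$ is the stabilizer in $Sp_4$ of the second basis vector.
\item $\psi$ is the standard character of $\Q_q$ of conductor $\Z_q$. Bessel functionals of type $(T,\Lambda)$ are as in~\cite[\S1]{Sa1}.
\item $\theta(\tau)=\sum_ne(n^2\tau)$, and $\langle v\rangle$ is a diamond operator.
\end{itemize}

\section{Preliminaries}

\subsection{Jacobi forms}
The action $\gamma F=F|\gamma^{-1}$ of $Sp_4(\Q)$ on Siegel cusp forms of weight $k$ and all levels extends to a smooth action of $Sp_4(\A_f)$, which corresponds to right translation of automorphic forms. In the same way $G^J(\A_f)$ acts on Jacobi cusp forms of a given index $m\in\Q_{>0}$. The $m$-th Fourier--Jacobi coefficient $F\mapsto\phi_m(F)$ is equivariant.

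Let $\cH$ be the space of cusp forms of weight $k-\frac12$ on congruence subgroups. A Jacobi cusp form $\phi=\sum c(n,r)e(n\tau+rz)$ of index $m$ has a finite theta decomposition $\phi=\sum_r h_r\theta_r$, with components
$$h_r=h_r(\phi)=\sum_nc(n,r)\,e\big((n-r^2/4m)\tau\big)\in\cH.$$
We use three consequences of the transformation law of the $\theta_r$; see~\cite[\S5]{EZ} and~\cite[\S2]{Sh1}.
\begin{enumerate}
\item[(J1)] A linear operator on $\cH$ commuting with the substitutions from $SL_2(\Q)$, applied to each $h_r$, gives an operator on Jacobi forms that commutes with $G^J(\A_f)$.
\item[(J2)] Let $q$ be odd, $q^j\|m$, and let $\phi$ be fixed by $H(\Z_q)$. Then each $\theta_r$ has level $\Gamma(q^j)$ at $q$, and its $SL_2(\Z_q)$-translates span a space of dimension at most $q^j$. If $\phi$ is fixed by $G^J(\Z_q)$, the same is true of $h_r$.
\item[(J3)] If $\phi$ is fixed by $\diag(v,v^{-1})\in SL_2(\widehat\Z)$, this element takes $h_r$ to a root of unity times $h_{r'}$, where $r'\equiv rv^{\pm1}$. The sign depends only on conventions.
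\end{enumerate}

\subsection{Integrality}
Fix an isomorphism $\C\simeq\overline\Q_2$ and let $\nu$ be the resulting valuation. For a modular or Jacobi form, $\nu$ denotes the infimum of the valuations of its coefficients; \emph{integral} means $\nu\ge0$. Our spaces are spanned by forms whose coefficients are integers of a cyclotomic field~\cite{Sh2}. So for a non-zero form the infimum is finite and attained. We write $\cO$ for the ring of integers of a sufficiently large finite extension of $\Q_2$, $\varpi$ for a uniformizer and $\F$ for the residue field. A bar denotes reduction, except in the statement of Theorem~B.

\begin{lemma}\label{l:int}
Let $q$ be an odd prime. Then $\nu$ is invariant under $G^J(\Q_q)$ on Jacobi forms and under $Sp_4(\Q_q)$ on Siegel forms.
\end{lemma}
\begin{proof}
By strong approximation, elements of $U(\Q_q)$, of $H(\Q_q)$, and of the subgroup $SL_2(\Q_q)$ of the Siegel Levi act on a given form as rational elements of the same groups. These permute the coefficients up to roots of unity. It remains to treat $SL_2(\Z_q)\subset G^J(\Q_q)$. It preserves $\nu$ on elliptic modular forms of integral weight by~\cite[VII, Cor.~3.12]{DR}. Let $q'\ne q$ be an odd prime. By Fourier inversion in $r$ modulo large powers of $q'$, $\nu(\phi)$ is the infimum of $\nu\big((x\phi)(\tau,0)\big)$ over $x\in H(\Q_{q'})$. These specializations commute with $SL_2(\Z_q)$, and the lemma follows.
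\end{proof}

\subsection{Half-integral weight forms modulo $2$}
Let $h\in S_{k-1/2}(\Gamma_1(R))$ be integral. Since $\theta\equiv1\pmod2$, the series $\overline h$ is the reduction of the form $h\theta$ of weight $k$. So the operators $T_q$ and $\langle q\rangle$, $q\nmid R$, act on it. A maximal ideal of their algebra gives a semisimple representation $\rb$ of $\Gal(\overline\Q/\Q)$ in $GL_2(\overline\F_2)$, unramified outside $R$. We say that $\rb$ \emph{appears in} $\overline h$ if the corresponding component of $\overline h$ is non-zero.

Fix an odd prime $\ell$, and let $E$ be the unramified quadratic extension of $\Q_\ell$. Call $\rb$ \emph{special} if its restriction to a decomposition group at $\ell$ is induced from a character $\eta$ of $E^\times$ that differs from its conjugate on $1+\ell^3\cO_E$. That restriction is then irreducible, with conductor exponent at least $8$. A twist of a special representation is special.

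\begin{lemma}\label{l:flat}
There is a projector $h\mapsto h^\flat$ of $\cH$, commuting with the substitutions from $GL_2(\Q)^+$, with the following properties.
\begin{enumerate}
\item $\nu(h^\flat)\ge\nu(h)$.
\item If $h$ is integral and on some $\Gamma_1(R)$, then $\nu(h^\flat)=0$ if and only if a special representation appears in $\overline h$.
\item If $h$ has level $\Gamma(\ell^3)$ at $\ell$, then $h^\flat=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $S_{k-1/2}(\Gamma_1(R))$ the operators $T(q^2)$ and $\langle q\rangle$, $q\nmid R$, are simultaneously diagonalizable and preserve integrality. Let $c,c',c''$ be the coefficients of $h,\langle q\rangle h,\langle q\rangle^2h$. By~\cite[Thm.~1.7]{Sh1}, the $n$-th coefficient of $T(q^2)h$ reduces to
$$c(q^2n)+\mathbf 1_{q\nmid n}\,c'(n)+c''(n/q^2).$$
This is also the $n$-th coefficient of $T_q^2\overline h$. Hence exactly one $\rb$ appears in the reduction of an eigenform scaled to have $\nu=0$: the squares of its Frobenius traces are the reduced eigenvalues, and its determinant is the reduced character.

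Let $\cH^\flat$, respectively $\cH^\sharp$, be the span of the $h(a\tau)$ with $a\in\Q_{>0}$ and $h$ an eigenform whose $\rb$ is special, respectively not special. Then $\cH=\cH^\flat\oplus\cH^\sharp$. The operators $U_n$ and $V_n$, twists by Dirichlet characters, and Fricke involutions take eigenforms to eigenforms and change $\rb$ by a twist; see~\cite{Sh1} and~\cite[\S3]{SS}. A rational translation is a linear combination of products of the first three kinds of operators. So both summands are stable under $GL_2(\Q)^+$, and we take the projection onto $\cH^\flat$.

In level $\Gamma_1(R)$ this is the idempotent of the Hecke algebra over $\cO$ attached to a set of maximal ideals, which gives (1) and (2). In (3), a rescaling of $h$ has level $\Gamma_1(R)$ with $\ell^7\nmid R$, and the conductor exponent of $\rb$ at $\ell$ is at most that of $R$ by~\cite{Ca1}.
\end{proof}

Using (J1) we define $\phi^\flat$ for Jacobi forms. We put $\nu^\flat(\phi)=\nu(\phi^\flat)$, and similarly on $\cH$. By Lemma~\ref{l:int}, $\nu^\flat$ is invariant under $G^J(\Q_q)$ for odd $q$.

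\section{The local results}\label{s:local}

\subsection{Prescribing the discriminant}
Let $F$ be tempered outside $S$. For a prime $q$ and $0\neq\Delta\in\Z_q$, let $F_{q,\Delta}$ be the part of the Fourier series of $F$ with $4\det T\in\Delta(\Z_q^\times)^2$. This condition on $T$ is periodic, and stable under the diagonal matrices of $G(\Z_q)$. So $F_{q,\Delta}$ is obtained by applying to $\Phi$ a finite linear combination $e_{q,\Delta}$ of elements of $U(\Q_q)$. If $e_{q,\Delta}\Phi\ne0$, then $F_{q,\Delta}$ is non-zero and tempered outside $S\cup\{q\}$.

\begin{lemma}\label{l:disc}
We have $F_{q,\Delta}\ne0$ in each of the following cases.
\begin{enumerate}
\item $\Phi$ is fixed by $G(\Z_q)$, $\pi_q$ is tempered, and $-\Delta$ is the discriminant of the maximal order of a quadratic \'etale $\Q_q$-algebra.
\item $q$ is odd, $\Phi$ is fixed by the Iwahori subgroup, $\pi_q$ is an unramified twist of the Steinberg representation, and $-\Delta$ is a non-square unit.
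\end{enumerate}
\end{lemma}
\begin{proof}
Under $G(\Q_q)$, $\Phi$ generates a copy of $\pi_q$; let $v$ be the corresponding vector.

(1) Let $T=[n,r,1]$ have discriminant $-\Delta$. The irreducible principal series $\pi_q$ has a non-zero Bessel functional $\beta$ of type $(T,1)$ by~\cite[Thm.~6.2.2]{RS2}, and $\beta(v)\neq0$ by Sugano's formula~\cite{Su}. Finally $\beta(e_{q,\Delta}v)=\beta(v)$.

(2) The Iwahori subgroup of $Sp_4(\Q_q)$ lies in the conjugate $K'$ of $Sp_4(\Z_q)$ by $\diag(1,1,q,q)$, which contains $U(q^{-1}\Z_q)$. Under $K'$, the vector $v$ generates the Steinberg representation of $Sp_4(\F_q)$, of dimension $q^4$. The translates of $v$ are indexed by the chambers of the building, and their sum around each panel is zero. By descending induction on the distance from the base chamber, the $q^4$ chambers opposite to it span, so they form a basis. The group $U(q^{-1}\Z_q)/U(\Z_q)$ permutes them freely. So the translate of $v$ by the longest Weyl element generates the regular representation of this group when the base chamber is the one fixed by it. Choose the base chamber in this way and opposite to the chamber of $v$, which is possible because the Iwahori subgroup reduces into the parabolic opposite to $U$. Then that translate is $v$ itself. Thus $v$ has a non-zero component for every class of $T$ modulo $q$.
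\end{proof}

\subsection{A Howe vector}
Let $\ell$ be odd, and let $\pi_\ell$ be tempered and unramified, with trivial central character and spherical vector $v_0$. Define $P(X)=\sum_{i=0}^4b_iX^i$ by $P(\ell^{1/2-s})=L(s,\pi_\ell)^{-1}$, so that $b_0=1$. Put
$$t_\ell=\diag(\ell,1,1,\ell),\qquad\alpha=\diag(1,\ell,1,\ell^{-1}),\qquad y=P(t_\ell)v_0 .$$
The vector $v_1$ below is a Howe vector in the sense of Baruch~\cite{Ba}.

\begin{proposition}\label{p:howe}
There is a non-zero $v_1\in\pi_\ell$ whose translates $v_u=\diag(u,u,1,1)v_1$, $u\in\Z_\ell^\times$, depend only on $u$ modulo $\ell^2$ and have the following properties.
\begin{enumerate}
\item Each $v_u$ is a $\Z[1/\ell,\mu_{\ell^\infty}]$-linear combination of $Sp_4(\Q_\ell)$-translates of $v_0$.
\item Let $T=[n,r,m]$ with $n\in\Z_\ell$, $r\in\Z_\ell^\times$, $m\in\ell^4\Z_\ell$. There is $\gamma\in Sp_4(\Z_\ell)$ such that
$$\beta(y)=\ell^6\sum_{u\in(\Z/\ell^2)^\times}\beta(\gamma v_u)$$
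for every Bessel functional $\beta$ of type $(T,\Lambda)$ with $\Lambda$ unitary.
\item Each $v_u$ has an $Sp_4(\Q_\ell)$-translate that is fixed by $H(\Z_\ell)$, on which $x_3(\ell^{-1}\Z_\ell)$ acts by a non-trivial character, and on which the elements $\gamma\equiv1\pmod{\ell^3}$ of $SL_2(\Z_\ell)$ act by
$$\xi(\gamma)=\psi\big(\ell^{-4}\tr(A(\gamma-1))\big).$$
Here $A\in M_2(\Z_\ell)$ has trace zero, and its characteristic polynomial is irreducible modulo $\ell$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $v\mapsto W_v$ be the Whittaker model for the character equal to $\psi$ on $x_0$ and $x_1$, with $W_{v_0}(1)=1$. Let $K(\ell^2)$ be the principal congruence subgroup of $G(\Z_\ell)$, and put $\delta=\diag(\ell^{-2},\ell^{-6},\ell^2,\ell^6)$ and $C=\delta K(\ell^2)\delta^{-1}$. The Whittaker character on the positive unipotent part of $C$ extends to a character of $C$ that is trivial on the diagonal and negative parts. Let $v_1$ be the projection of $v_0$ to its eigenspace. The diagonal and negative parts fix $v_0$, so $v_1$ is a twisted average over the positive part. This gives (1) and $W_{v_1}(1)=1$.

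(2) For a unitary character $\chi$ consider Novodvorsky's integral
$$Z(v,\chi)=\int_{\Q_\ell^\times}\int_{\Q_\ell}W_v\big(\diag(a,a,1,1)x_-(b)\big)\chi(a)|a|^{s-3/2}\,db\,d^\times a,$$
continued to $s=\frac12$, where it is regular because $\pi_\ell$ is tempered~\cite{TB}. It is invariant under $x_-$ and $x_3$. It transforms by $\psi$ under $x_1$ and by $\chi(a)^{-1}$ under $\diag(a,a,1,1)$. So for a suitable Weyl element $w\in SL_2(\Z)$, the form $\beta_\chi(v)=Z(wv,\chi)$ is a Bessel functional for $T_0=[0,1,0]$, on which $t_\ell$ acts by $\chi(\ell)$. It is non-zero, and by uniqueness~\cite[Thm.~6.3.2]{RS2} the $\beta_\chi$ exhaust, up to scalars, the Bessel functionals for $T_0$ with unitary character.

We have $\beta_\chi(v_0)=L(\frac12,\pi_\ell\otimes\chi)$ for unramified $\chi$ by~\cite[\S7.1]{RS1}. Hence $\beta_\chi(y)$ is $1$ for unramified $\chi$ and $0$ otherwise. Next, translating on the right by $x_2(\ell^{-6}\Z_\ell)\subset C$ shows that $W_{v_1}(\diag(a,a,1,1)x_-(b))$ vanishes unless $b\in\ell^6\Z_\ell$, in which case $x_-(b)\in C$. Translating by $x_0(\ell^{-2}\Z_\ell)$ then forces $a\in1+\ell^2\Z_\ell$, and for such $a,b$ the value is $1$. It follows that
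$$\beta_\chi(y)=\ell^6\sum_u\beta_\chi(w^{-1}v_u).$$
This is (2) for $T_0$. For the given $T$, Hensel's lemma yields $T=A_0^TT_0A_0$ with $A_0\in GL_2(\Z_\ell)$ having upper right entry in $\ell^4\Z_\ell$. The element $\diag(A_0,(A_0^T)^{-1})$ fixes $t_\ell^iv_0$ for $0\le i\le4$, hence fixes $y$. It carries the identity for $T_0$ to the one for $T$.

(3) The group $K(\ell^2)\cap Sp_4$ acts on $\delta^{-1}v_u$ by $\gamma\mapsto\psi(\ell^{-4}\tr(Y(\gamma-1)))$, where $Y\in\mathfrak{sp}_4(\Z_\ell)$ is nilpotent and regular modulo $\ell$. Write $(\ ,\ )$ for the symplectic form and choose $x\in\Z_\ell^4$ with $c=(Y^3x,x)$ a unit. Replacing $x$ by $x+bY^2x$ preserves $c$ and adds $2bc$ to $c'=(Yx,x)$. So we may assume that $-c/c'$ is a non-square unit.

The plane spanned by $x,Yx$ is unimodular. Its orthogonal complement is spanned by $x'=Y^2x-(c/c')x$ and $Yx'$, and the compression $A$ of $Y$ to this complement satisfies $A^2=-c/c'$. Conjugate by $Sp_4(\Z_\ell)$ so that $x$ becomes the second basis vector and the complement becomes the plane of our $SL_2$. The character is then trivial on $x_1(\ell^2\Z_\ell)$ and $x_2(\ell^2\Z_\ell)$, since $Yx$ is orthogonal to the complement. On $x_3(b)$ it is $\psi(\pm\ell^{-4}c'b)$, and on $SL_2$ it is given by $A$. Now translate by $\alpha^{-2}$.
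\end{proof}

\section{Construction of an elliptic cusp form}\label{s:construct}

\subsection{Assumptions and results}
In this section $F$ is tempered outside $S$, and every $D$ occurring in $F$ lies in $D_0(\Z_q^\times)^2$ for all $q\in S$. Let $D_S$ be the $S$-part of $D_0$. Fix a prime
$$\ell\equiv1\pmod{8\textstyle\prod_{q\in S}q}.$$
Thus $\ell$ splits in every quadratic field unramified outside $S$.

\begin{proposition}\label{p:main}
There are a constant $C_0$ and a set $\cP$ of primes of positive density, disjoint from $S\cup\{\ell\}$, with the following property. For each $p\in\cP$ there are an integer $R$ whose set of prime factors is $S\cup\{\ell,p\}$, an integer $r$ prime to $\ell p$, and an integral $f\in S_k(\Gamma_1(R))$ such that:
\begin{enumerate}
\item a special representation appears in $\overline f$;
\item if the $n$-th coefficient of $\langle v\rangle\overline f$ is non-zero, then $D_Sn$ occurs in $F$ and $D_Sn\equiv-(rv^{\pm1})^2\pmod{\ell p}$, with the sign independent of $n,v$;
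\item the newforms involved in $f$ fall into at most $C_0p$ classes under twisting by characters modulo $p$.
\end{enumerate}
\end{proposition}

Before proving this we record the possible images.

\begin{lemma}\label{l:image}
Let $\rb$ be special and unramified outside $S\cup\{\ell,p\}$. Its projective image is one of the following:
\begin{enumerate}
\item $SL_2(\F_Q)$, with $Q\ge16$ a power of $2$;
\item a dihedral group of order $2n$ with $n>1$ odd, generated by the images of the inertia groups above $p$.
\end{enumerate}
In either case at least a third of its elements have non-zero trace.
\end{lemma}
\begin{proof}
The projective image is irreducible and has an element of order $\ell^3$. By Dickson's classification in characteristic $2$, it is as in (1), or dihedral of order $2n$ with $n$ odd. In the second case consider the corresponding quadratic field. It is unramified at $\ell$, where inertia has odd order, and it is inert there because $\rb$ is locally irreducible. By the choice of $\ell$ it ramifies at $p$. So inertia at $p$ contains a reflection, whose conjugates generate the group. The proportion of elements of trace zero is $Q/(Q^2-1)$ in (1) and $(n+1)/2n$ in (2).
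\end{proof}

\subsection{Proof of Proposition~\ref{p:main}}
Identify the $G(\Q_\ell)$-span of $\Phi$ with $\pi_\ell$, and write $F_v$ for the classical form attached to $v$. Thus $F_{v_0}=F$. By condition (2) in the definition of temperedness outside $S$, the local elements $t_\ell$ and $\alpha$ act on $F$ as the rational ones do. In particular
\begin{equation}\label{e:Fy}
F_y(\tau,z,\tau')=\sum_{i=0}^4b_iF(\ell^{-i}\tau,z,\ell^i\tau').
\end{equation}
By Lemma~\ref{l:int} the Hecke operators at $\ell$ do not decrease $\nu$. So their eigenvalues, and with them the $b_i$, are integral.

\smallskip\noindent\emph{Step 1: normalization.}
As $v_1\ne0$, strong approximation shows that $F_{v_u}\neq0$ for some $u$. Scale $F$ so that $\min_u\nu(F_{v_u})=0$. Let $F'$ be the form attached to the translate in Proposition~\ref{p:howe}(3) of a $v_u$ attaining the minimum. Then $\nu(F')=0$.

For $T>0$, expand the $T$-th Fourier coefficient along the compact quotient of the torus attached to $T$. This writes $v\mapsto a(T;F_v)$ as a sum, finite for each $v$, of Bessel functionals with unitary characters. So Proposition~\ref{p:howe}(2) and Lemma~\ref{l:int} give
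\begin{equation}\label{e:lower}
\nu\big(a([n,r,m];F_y)\big)\ge0\qquad(n,r,m\in\Z,\ \ell\nmid r,\ \ell^4\mid m).
\end{equation}
Note that $F$ itself need not be integral.

\smallskip\noindent\emph{Step 2: the set $\cP$.}
Choose $m$ with $\nu(\phi_m(F'))=0$. By Proposition~\ref{p:howe}(3), $m$ is an integer prime to $\ell$. Let $q\mid m$, $q\notin S$. If the reduction of $\phi_m(F')$ were supported on $q\mid n$, it would be fixed by $x_0(q^{-1}\Z_q)$ and $SL_2(\Z_q)$, hence by $SL_2(\Q_q)$. It would then be supported on $n=0$, which is impossible. So we may delete the terms with $q\mid n$ and keep a non-zero reduction, without changing the invariance at other primes. Doing this for each such $q$, we find $T=[n,r,m]$, primitive outside $S\cup\{\ell\}$, with $\nu(a(T;F'))=0$.

Let $m_0$ be the $S$-part of $m$. Identify $\Q^2$ with $\Q(\sqrt{-\det T})$ so that $(0,1)^T$ corresponds to $1$ and $x^TTx$ is $m$ times the norm of $x$. Take a finite set of primes containing $S\cup\{\ell\}$, outside which $m$ is a unit and $\Z^2$ is the maximal order. At $S\cup\{\ell\}$ ask $x$ to be close to $1$. At the other primes of this set ask $x$ to be close to an integral vector where $T$ takes a unit value. By Chebotarev's theorem for a ray class field, a positive density of the primes of degree one are generated, outside this set, by such an $x$.

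We thus get a set $\cP$ of positive density and, for each $p\in\cP$, a primitive $x\in\Z^2$ congruent to $(0,1)^T$ modulo the level of $F'$, with $x^TTx=m_0p$. Complete $x$ to the second column of a matrix in the corresponding principal congruence subgroup of $SL_2(\Z)$. The invariance of $F'$ gives
$$\nu(\phi_{m_0p}(F'))=0\qquad(p\in\cP).$$
Fix $p\in\cP$ from now on.

\smallskip\noindent\emph{Step 3: special representations.}
Let $h$ be a theta component of $\phi_{m_0p}(F')$ with $\nu(h)=0$. By (J2) the theta series involved have level prime to $\ell$. So $h\theta$ transforms by the character $\xi$ at $\ell$. Every cuspidal representation contributing to $h\theta$ therefore contains at $\ell$, after a twist, an unramified simple stratum of level $3$. By~\cite[\S\S14, 19, 34]{BH}, its local parameter is induced from a character of $E^\times=\Q_\ell(A)^\times$ that differs from its conjugate on $1+\ell^3\cO_E$. This group is pro-$\ell$, so the property survives reduction modulo $2$. By~\cite{Ca1}, every representation appearing in the reduction of a rescaling of $h$ is special. Hence
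$$\nu^\flat(\phi_{m_0p}(F'))=0.$$

\smallskip\noindent\emph{Step 4: return to $F$.}
We have $Sp_4(\Q_\ell)=G^J(\Q_\ell)\,\alpha^\Z\,Sp_4(\Z_\ell)$. By Proposition~\ref{p:howe}(1), $F'$ is a finite $\cO$-linear combination, independent of $p$, of forms $x\alpha^iF$ with $x\in G^J(\Q_\ell)$. Up to a power of $\ell$, $\phi_m(\alpha^iF)$ equals $\phi_{m\ell^{2i}}(F)(\tau,z/\ell^i)$, and these two forms have the same theta components. So there is a least integer $j$ such that
$$\nu^\flat(\phi_m(F))\le0,\qquad m=m_0p\,\ell^j,$$
and $j$ is bounded independently of $p$. By (J2) and Lemma~\ref{l:flat}(3), $j\ge4$.

We claim that
\begin{equation}\label{e:prim}
\nu^\flat\big(h_r(\phi_m(F))\big)\le0\quad\text{for some $r$ prime to $\ell p$.}
\end{equation}
Work in the $\cO$-module of Jacobi forms of index $m$ modulo those with $\nu^\flat>0$, and let $\phi\ne0$ be the class of $\phi_m(F)$. For $q\in\{\ell,p\}$, let $H_q^+$ be the pro-$q$ group generated by $x_1(q^{-1}\Z_q)$ and $x_2(q^{-1}\Z_q)$. It contains $x_3(q^{-2}\Z_q)$. The average of $\phi$ over $H_q^+$ is zero. For $q=p$ this is because $p^2\nmid m$.

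For $q=\ell$ we use the Hecke operator $K\alpha K$, where $K=Sp_4(\Z_\ell)$. Its cosets have representatives $x\alpha^i$ with $x\in G^J(\Q_\ell)$ and $|i|\le1$. The condition for $x\alpha$ to lie in $K\alpha K$ is that $\ell x\alpha$ be integral and of rank one modulo $\ell$. This forces $x\in G^J(\Z_\ell)$, as one sees by looking first at the last column. So the cosets with $i=1$ are the $\alpha xK$ with $x\in H_\ell^+/H(\Z_\ell)$. Take the Fourier--Jacobi coefficient of index $m/\ell^2$ in the eigenvalue equation for $F$. All terms except those with $i=1$ come from $\phi_{m/\ell^2}(F)$ or $\phi_{m/\ell^4}(F)$, so they have $\nu^\flat>0$ by the minimality of $j$. The terms with $i=1$ give the average over $H_\ell^+$, up to a unit and a rescaling of $z$. This proves the assertion.

The part of $\phi$ with $q\mid r$ is its average over $x_2(q^{-1}\Z_q)$. If it were all of $\phi$, then $\phi$, being fixed by $SL_2(\Z_q)$, would be fixed by $H_q^+$, and so be zero. Thus the part with $q\nmid r$ is non-zero. Applying this for $q=\ell$ and then for $q=p$ gives \eqref{e:prim}.

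\smallskip\noindent\emph{Step 5: the form $f$.}
Let $\phi^*$ be the part of $\phi_m(F_y)$ with $n\in\Z$, and let $h=h_r(\phi^*)$ with $r$ as in \eqref{e:prim}. By \eqref{e:lower}, $h$ is integral. By \eqref{e:Fy}, $h-h_r(\phi_m(F))$ is an $\cO$-linear combination of rational translates of the forms
$$h_r(\phi_{m/\ell^i}(F))(\tau/\ell^i),\qquad1\le i\le4,$$
all of which have $\nu^\flat>0$. Hence $\nu^\flat(h)=0$. Put
$$f(\tau)=h(4m\tau/D_S)\,\theta(4m\tau).$$
This has integral exponents and lies in $S_k(\Gamma_1(R))$ for an $R$ of the required kind. Lemma~\ref{l:flat}(2) gives (1).

The form $\phi^*$ is fixed by the diagonal torus of $SL_2(\widehat\Z)$. By (J3), $\langle v\rangle\overline f$ is a non-zero multiple of the reduction of $h_{r'}(\phi^*)(4m\tau/D_S)$, with $r'\equiv rv^{\pm1}$. The $n$-th coefficient of the latter form vanishes unless $D_Sn\equiv-r'^2\pmod{4m}$. By \eqref{e:Fy}, it is a linear combination of coefficients $a(T;F)$ with $4\det T=D_Sn$. This gives (2).

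Finally, $h(\tau)\theta(D_S\tau)$ has level $\Gamma(R_1p)$ with $R_1$ independent of $p$. By (J2) it generates a representation $V$ of $SL_2(\F_p)$ with $\dim V\le p$. So each newform involved in $f$ has bounded level away from $p$, and its component at $p$ contains an irreducible representation $V'$ of $GL_2(\F_p)$ lying over a constituent $V_0$ of $V$. Given $V_0$, the representation $V'$ is unique up to twist and $\dim V'\le2\dim V_0$. By the Eichler--Shimura isomorphism, $V'$ occurs $O(\dim V')$ times among these cusp forms: its multiplicity is bounded by the dimension of $H^1$ of finitely many fixed arithmetic groups, with coefficients of dimension $(k-1)\dim V'$. Summing over $V_0$ gives (3).\qed

\section{Linear forms on Galois groups}\label{s:groups}

\subsection{Non-vanishing on cosets}\label{s:hecke}
Let $f,R$ be as in Proposition~\ref{p:main}, and let $\cG_R$ be the Galois group of the maximal extension of $\Q$ unramified outside $R\infty$. Let $\T$ be the $\cO$-algebra generated by the $T_q$ and $\langle q\rangle$, $q\nmid R$, acting on the Hecke translates of $f$. The newforms involved in $f$ give a homomorphism $\cG_R\to\prod GL_2(\cO)$. Let $\widetilde\cM\subset\prod M_2(\cO)$ be the $\T$-span of its image, and put
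$$A=\T/\varpi\T,\qquad\cM=\widetilde\cM/\varpi\widetilde\cM .$$
Trace and determinant give an $A$-linear map $t:\cM\to A$ and a character $d:\cG_R\to A^\times$. They send $\mathrm{Frob}_q$ to $T_q$ and $\langle q\rangle$.

The composition factors of a localization $\cM_\m$, as a $\cG_R$-module, are those of the corresponding $\rb_\m$. If $\rb_\m$ is irreducible, then $\cM_\m\simeq M_2(A_\m)$, compatibly with $t$ and $d$; see~\cite{Ca2}. We take $\F$ so large that all irreducible constituents below are absolutely irreducible. Commutator subgroups are understood to be closed.

\begin{lemma}\label{l:span}
Let $\Gamma$ be a closed normal subgroup of $\cG_R$ on which $\rb_\m$ is irreducible. Let $\lambda:A\to\F$ be linear and non-zero on $A_\m$. There is $x_0\in\cG_R$ with $\lambda(t(x_0))\ne0$ such that, for all $h\in\cG_R$ and $x\in x_0h^2[\cG_R,\cG_R]\Gamma$, the function
$$\gamma\longmapsto\lambda\big(d(h)^{-1}t(x\gamma)\big)$$
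is non-constant on $\Gamma$.
\end{lemma}
\begin{proof}
Let $A_*$ be the product of the local factors of $A$ whose representations are isomorphic to $\rb_\m$ on $\Gamma$. The corresponding factor of $\cM$ is $M_2(A_*)$. As a $\Gamma$-module, it has no composition factor in common with the rest of $\cM$ or with the trivial module. So some $\varepsilon\in\F[\Gamma]$ of augmentation zero maps to its idempotent.

Matrix units lift modulo nilpotent ideals. Hence, after conjugation, the image $\mathcal B$ of $\F[\Gamma]$ in $M_2(A_*)$ is $M_2(A')$ for a local subalgebra $A'$ of $A_*$. The image of $\F[\cG_R]$ contains these matrix units, so it is the matrix algebra over a subalgebra containing all traces and determinants. It is therefore $M_2(A_*)$. We may thus choose $x_0$ with $\lambda(t(x_0\varepsilon))\ne0$. After multiplying $x_0$ by an element of $\Gamma$, we have both $\lambda(t(x_0))\ne0$ and $\lambda(t(x_0\mathcal B))\ne0$.

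The group $\cG_R$ acts on $\mathcal B$ by $A'$-algebra automorphisms, and these are inner since $A'$ is local. So the image of $\cG_R$ lies in $A_*^\times GL_2(A')$. It follows that commutators, and the elements $d(h)^{-1}h^2$, map into $\mathcal B^\times$. Therefore $d(h)^{-1}x\mathcal B=x_0\mathcal B$. If our function were constant, its linear extension would vanish on $\F[\Gamma]\varepsilon$, whose image is $\mathcal B$. This is a contradiction.
\end{proof}

\subsection{A bound independent of the level}

\begin{lemma}\label{l:group}
Let $A'$ be a finite commutative local $\F_2$-algebra with residue field $\F_Q$, $Q\ge16$. Let $\Gamma\subset SL_2(A')$ be a perfect subgroup that surjects onto $SL_2(\F_Q)$. If an additive map $\mu:M_2(A')\to\F_2$ is non-constant on $\Gamma$, then it takes each value on at least a quarter of $\Gamma$.
\end{lemma}
\begin{proof}
Let $\mathfrak n$ be the maximal ideal, and regard $\F_Q$ as a subfield of $A'$. The kernel of reduction is a $2$-group, so a generator of the diagonal torus of $SL_2(\F_Q)$ lifts to an element of $\Gamma$ of odd order. After conjugation, $\Gamma$ contains $\mathsf T=\{\diag(u,u^{-1}):u\in\F_Q^\times\}$. Let $\Gamma^+$ and $\Gamma^-$ be the groups of upper and lower unipotent matrices in $\Gamma$. Since $\mathsf T$ normalizes them, their off-diagonal entries form $\F_Q$-vector spaces.

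We first show that $\Gamma^+$ and $\Gamma^-$ generate $\Gamma$. Put
$$\mathfrak J=\begin{pmatrix}\mathfrak n&A'\\\mathfrak n&\mathfrak n\end{pmatrix},\qquad I_i=SL_2(A')\cap(1+\mathfrak J^i).$$
The $I_i$ form a central series of the $2$-group $I_1$. Each is the product of its intersections with the lower unipotent, diagonal and upper unipotent subgroups $I^-,I^0,I^+$ of $I_1$. These three abelian groups have no $\Z[\mathsf T]$-composition factor in common, because $-1$ is not a power of $2$ modulo $Q-1$.

We claim that any $\mathsf T$-stable subgroup of $I_1/I_i$ is the product of its intersections with the images of $I^-,I^0,I^+$. To pass from $i$ to $i+1$, note that each of these images, together with the central group $I_i/I_{i+1}$, generates an abelian group. As $\mathsf T$ has odd order, a $\mathsf T$-stable subgroup of that abelian group splits according to the three kinds of composition factors. The claim follows by induction.

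Apply the claim to $\Gamma\cap I_1$ and to its analogue for the transpose of $\mathfrak J$. These two groups generate $\Gamma$. So $\Gamma$ is generated by $\Gamma^+$, $\Gamma^-$ and diagonal matrices. Hence $\Gamma^+$ and $\Gamma^-$ generate a normal subgroup with abelian quotient, which is all of $\Gamma$.

Next, let $\varphi:M_2(A')\to\F_Q$ be $\F_Q$-linear and not identically zero on $\Gamma$. We show that $\varphi\ne0$ on at least half of $\Gamma$. For $\gamma\in\Gamma$, let $o(\gamma)$ be the least $i\ge0$ such that $\varphi(\gamma s_1\cdots s_i)\ne0$ for some $s_1,\dots,s_i\in\Gamma^+\Gamma^-$. Choose $s\in\Gamma^+\Gamma^-$ uniformly at random. We always have $o(\gamma s)\le o(\gamma)+2$.

For fixed $\gamma,\gamma'$, the function $s\mapsto\varphi(\gamma s\gamma')$ is affine in each of the two off-diagonal parameters. If it is not identically zero, it vanishes with probability at most $2/Q$. So, with probability at least $1-2/Q$, we have $o(\gamma s)\le\max(o(\gamma)-1,0)$. Now take $\gamma$ uniform as well. Then $\gamma s$ is uniform, and
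$$0=\mathbb E\big(o(\gamma s)-o(\gamma)\big)\le\frac4Q-\Big(1-\frac2Q\Big)\Pr(\varphi(\gamma)=0).$$
Thus $\Pr(\varphi(\gamma)=0)\le4/(Q-2)<1/2$.

Finally, write $\mu=\tr_{\F_Q/\F_2}\circ\varphi$ with $\varphi$ linear over $\F_Q$. Since $\varphi$ is non-constant, there is $s$ in one of $\Gamma^\pm$, say $\Gamma^+$, such that $\gamma\mapsto\varphi(\gamma(s-1))$ is not identically zero. This function is then non-zero for at least half of the $\gamma$. For each such $\gamma$, the function $\varphi$ is affine and non-constant on $\gamma\Gamma^+$, so $\mu$ takes each value on exactly half of that coset.
\end{proof}

\section{The global results}

\subsection{Proof of Theorem A}
Give $\cG=\Gal(\overline\Q/\Q)$ its Haar probability measure, and let $\cG_K$ denote the subgroup fixing a field $K$. For $\mathbf g=(g_1,\dots,g_\kappa)\in\cG^\kappa$, the cyclotomic character of $g_1\cdots g_\kappa$ defines a square class in $\Z_q^\times$, which we call the \emph{class of $\mathbf g$ at $q$}. Let $D_S$ be the $S$-part of $D_0$, and let $\mathcal Y$ be the set of $\mathbf g$ having the class of $D_0/D_S$ at every $q\in S$.

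Call a subset of $\cG^\kappa$ \emph{good} if it is open, closed and stable under conjugation, and if $D_Sp_1\cdots p_\kappa$ occurs in $F$ whenever the $p_i$ are distinct large primes with Frobenius tuple in the subset. Finite unions of good sets are good. Let $\mathcal Z$ be the closed set of points of $\mathcal Y$ lying in no good set.

As $(p_1,\dots,p_\kappa)$ runs over tuples of distinct primes with product at most $X$, the Frobenius classes become equidistributed, and the tuples with a bounded entry are negligible. This follows from Chebotarev's theorem by the usual induction in Landau's count of almost primes. By compactness, it therefore suffices to show that $\mathcal Z$ has measure zero.

Suppose not. Then there are a finite Galois extension $K/\Q$ and a coset $\Omega\subset\mathcal Y$ of $\cG_K^\kappa$ in which $\mathcal Z$ has relative measure greater than $1-3^{-\kappa}/16$. Let $S'\supset S$ be a finite set containing the primes ramified in $K$. Passing to a suitable smaller coset, we may assume that $K$ contains all quadratic fields unramified outside $S'$. The classes at $S'$ are then constant on $\Omega$.

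Keep only those terms of $F$ for which $4\det T/D_S$ has these classes at $S'$. The result is non-zero: at $S$ this is because $D_0$ occurs, and at the remaining primes we apply Lemma~\ref{l:disc}(1). It is tempered outside $S'$. Apply Section~\ref{s:construct} to it, obtaining $\ell$, $C_0$ and $\cP$.

Let $p\in\cP$, and use the notation of Section~\ref{s:hecke} for the corresponding $f$. Let $\lambda(a)$ be the first coefficient of $a\overline f$, for $a\in A$. Let $\m$ correspond to a special representation appearing in $\overline f$. By Proposition~\ref{p:main}(2), all Hecke translates of $\overline f$ are supported on indices prime to $R$. So $\lambda$ is non-zero on $A_\m$. By the same statement, the set
$$\cN_p=\{\mathbf g:\ \lambda\big(d(h)^{-1}t(g_1)\cdots t(g_\kappa)\big)\ne0\text{ for some }h\}$$
is good, and all its elements have the same classes at the primes dividing $R$. At $S'$ these are the classes of $\Omega$, and at $\ell$ and $p$ they are those of $-D_S$.

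Call $(g_2,\dots,g_\kappa)$ \emph{regular} if each $\rb_\m(g_i)$, $i\ge2$, has non-zero trace. In that case
$$\lambda'(a)=\lambda\big(a\,t(g_2)\cdots t(g_\kappa)\big)$$
is non-zero on $A_\m$, so Lemma~\ref{l:span} applies to it. The element $x_0$ of that lemma satisfies $(x_0,g_2,\dots,g_\kappa)\in\cN_p$. We now separate two cases, according to Lemma~\ref{l:image}.

\smallskip\noindent\emph{Case 1: for some $p$, the projective image of $\rb_\m$ is $SL_2(\F_Q)$.}
Let $K_1$ be the field cut out by this projective representation. Let $A_1$ be the product of the local factors of $A$ whose projective representations cut out $K_1$.

The field $K_1$ is ramified at $\ell$, so it is not contained in $K$. Nor is it contained in the field cut out by any factor $\cM_{\m'}$ outside $A_1$. Indeed the Galois group of that field is an extension, with solvable kernel, of the projective image of $\rb_{\m'}$, which is solvable or simple. If several normal subgroups surject onto a non-abelian simple quotient, so does their iterated commutator, and hence their intersection. So the subgroup of $\cG_R$ acting trivially on $K$ and on all these $\cM_{\m'}$ surjects onto $\Gal(K_1/\Q)$. So does its smallest closed normal subgroup $\Gamma$ with prosolvable quotient. The group $\Gamma$ is normal in $\cG_R$, and all its finite quotients are perfect.

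On $\Gamma$, each residual representation belonging to $A_1$ has determinant one, and so factors through an embedding of $\Gal(K_1/\Q)=SL_2(\F_Q)$ in $SL_2(\F)$. Any such embedding is conjugate to a Frobenius twist of the standard one. After conjugation, the image of $\Gamma$ therefore lies in $SL_2(A')$, where $A'\subset A_1$ consists of the elements whose residues are the corresponding Frobenius conjugates of a single element of $\F_Q$. This ring is local with residue field $\F_Q$, and Lemma~\ref{l:group} applies.

Let $\Omega'$ be the quarter of $\Omega$ having the classes of $-D_S$ at $\ell$ and $p$. Viewed in $\cG_R^\kappa$, it is a union of cosets of $\Gamma^\kappa$. By Lemma~\ref{l:image}, regular tuples make up at least $3^{1-\kappa}$ of each coset. Let $\mathbf g\in\Omega'$ have $(g_2,\dots,g_\kappa)$ regular. All quadratic characters of $\cG_R$ agree on $g_1$ and $x_0$, so $g_1\in x_0h^2[\cG_R,\cG_R]$ for some $h$.

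By Lemma~\ref{l:span}, the function $\gamma\mapsto\lambda'(d(h)^{-1}t(g_1\gamma))$ is non-constant on $\Gamma$. It is a constant plus an additive function of the image of $\gamma$ in $M_2(A')$. Compose it with a suitable additive map $\F\to\F_2$. Lemma~\ref{l:group} shows that it is non-zero on at least a quarter of $\Gamma$. So $\cN_p$ has relative measure at least $3^{1-\kappa}/16$ in $\Omega$, contrary to the choice of $\Omega$.

\smallskip\noindent\emph{Case 2: for every $p$, the projective image of $\rb_\m$ is dihedral.}
Let $\Omega'$ be the half of $\Omega$ having the class of $-D_S$ at $\ell$. Let $K'\supset K(\sqrt\ell)$ be any finite Galois extension of $\Q$ unramified at $p$. We claim that in each coset of $\cG_{K'}^\kappa$ in $\Omega'$, the set $\cN_p$ has relative measure at least $c/p$, where $c=3^{1-\kappa}/(8C_0)$.

Let $\Gamma\subset\cG_{K'}$ be the closed subgroup generated by the inertia groups above $p$. By Lemma~\ref{l:image} it surjects onto the projective image. So $\rb_\m$ is irreducible on $\Gamma$, and regular tuples have relative measure at least $3^{1-\kappa}$. Fix $\mathbf g$ in our coset with $(g_2,\dots,g_\kappa)$ regular. The classes of $g_1$ and $x_0$ agree at $S'\cup\{\ell\}$. Hence, in $\cG_R$, we have $g_1\in x_0h^2[\cG_R,\cG_R]\Gamma$ for some $h$, and this remains true when $h$ is multiplied by an element of $\Gamma$.

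For each of these $h$, Lemma~\ref{l:span} shows that $x\mapsto\lambda'(d(h)^{-1}t(x))$ is non-zero somewhere on $g_1\cG_{K'}$. By Proposition~\ref{p:main}(2) and Chebotarev's theorem, its support there lies in just one of the $p-1$ cosets of $\cG_{K'(\zeta_p)}$. As $h$ varies, $(p-1)/2$ different cosets arise.

On such a coset our function is the reduction of an $\cO$-linear form on the $\cO$-span of $\cG_{K'(\zeta_p)}$ in $\widetilde\cM$. This span has rank at most $4C_0p$ by Proposition~\ref{p:main}(3). So the translates of the function span a space of dimension at most $4C_0p$. The supports of a basis of translates cover the coset, so the support of the function has relative measure at least $1/(4C_0p)$. This proves the claim.

Each $\cN_p$ is a union of cosets for a finite Galois extension unramified outside $S'\cup\{\ell,p\}$. We may therefore apply the claim to the primes of $\cP$ in turn, each time including in $K'$ the fields used earlier. The relative measure of $\mathcal Z$ in $\Omega'$ is at most
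$$\prod_{p\in\cP}\Big(1-\frac cp\Big)=0 .$$
So its relative measure in $\Omega$ is at most $\frac12$, again a contradiction.\qed

\subsection{Proofs of Theorems B and C}
Since $k\ge4$, the component $\pi_\infty$ is in the holomorphic discrete series. So $\pi$ can be CAP only if it is of Saito--Kurokawa type; see~\cite[\S4]{PS}. Such representations have no generic local component~\cite{PSh}. As $\pi_q$ is a twist of the Steinberg representation for $q\mid M$, this can happen only when $M=1$.

In that case $F$ is the lift of a level one form of weight $2k-2$. By~\cite{EZ} and~\cite{KZ}, an admissible $d$ occurs in $F$ exactly when the twist of that form by the character of $\Q(\sqrt{-d})$ has non-zero central value. All these twists have root number $+1$, so (H) follows from~\cite[Thm.~B]{FH}.

Otherwise $\pi_q$ is tempered for $q\nmid M$ by~\cite[Thm.~3.3]{We}. So $F$ is tempered outside $S=\{q:q\mid2MN\}$. The admissible $d$ fall into finitely many classes modulo $\prod_{q\in S}(\Z_q^\times)^2$. Fix one, and apply Lemma~\ref{l:disc} successively at the primes of $S$, using part (2) for $q\mid M$ and part (1) otherwise. We find that some $D_0$ in this class occurs in $F$. Theorem~A now shows that almost all $d$ in the class with $\kappa$ odd prime factors occur in $F$.

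For each such $d$, \cite[\S8.3]{Sa1} supplies a $\Lambda$ with $a(\Lambda)\ne0$, and \cite[\S8.5]{Sa1} gives the stated identity. This proves Theorem~B.

By~\cite[\S8.3]{Sa1}, $a(\Lambda)\neq0$ means that $\pi$ has a non-zero global Bessel period for $(L,\Lambda)$. By~\cite[Thm.~1.1(1)]{FM} and the remarks following it, a cuspidal representation with trivial central character that has such a period, and has one tempered unramified component, satisfies $L^\Sigma(\frac12,\pi\times\rho(\Lambda))\neq0$ for all sufficiently large $\Sigma$. This proves Theorem~C.\qed

\section{Further questions}
If $F$ is not a Saito--Kurokawa lift, one expects every sufficiently large admissible $d$ to occur in $F$. We have not proved this, nor density one among all admissible $d$ with the number of prime factors unrestricted. A typical integer has many prime factors at which any fixed residual representation has trace zero, so our method would need Chebotarev estimates that are uniform as $\ell$ and $p$ grow. For the same reason we obtain no rate of convergence in Theorem~A.

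For Saito--Kurokawa lifts the vector of Proposition~\ref{p:howe} does not exist. There the density one statement would be a case of Goldfeld's conjecture for twists with a fixed number of prime factors, and our argument does not apply to it.

\end{document}
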